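# The exponent 1/2 is optimal for damped waves on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anantharaman and Léautaud showed that observability of the Schrödinger equation forces damped waves to decay like $t^{-1/2}$, and asked whether this rate is optimal on the torus. We prove that the exponent $1/2$ is optimal on the square two-torus, even for continuous damping, and that it is the exact exponent for the indicator function of a generic measurable set. In contrast, every bounded damping that is bounded below on an open set has exponent strictly greater than $1/2$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, and write $\|\cdot\|$ for $L^2$ norms. A *damping* is a nonnegative function $W\in L^\infty(\mathbb T^2)$ that is not zero almost everywhere. The equation
$$\partial_t^2u-\Delta u+W\partial_tu=0$$
*decays at rate* $t^{-\alpha}$ if all its solutions satisfy
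$$\|\nabla u(t)\|+\|\partial_tu(t)\|\le Ct^{-\alpha}\big(\|u(0)\|_{H^2}+\|\partial_tu(0)\|_{H^1}\big),\qquad t\ge1 .$$
Let $\alpha(W)$ be the supremum of such $\alpha$. For $\lambda>0$ put
$$P_\lambda=-\Delta-\lambda^2,\qquad \mathcal R_W(\lambda)=\|(P_\lambda+i\lambda W)^{-1}\|_{L^2\to L^2}.$$
The inverse exists by the Fredholm alternative, since an eigenfunction cannot vanish on a set of positive measure. By [BT] and [AL, Prop. 2.4], decay at rate $t^{-\alpha}$ is equivalent to
$$\mathcal R_W(\lambda)=O(\lambda^{1/\alpha-1}),\qquad\lambda\to\infty. \tag{1}$$

### Previous results

- Every damping gives the rate $t^{-1/2}$. This follows from Anantharaman–Léautaud [AL, Thm. 2.3] and the observability theorem of Burq–Zworski [BZ]. Whether this is optimal on the torus is Question (3) of [AL, §2C].
- To my knowledge, the slowest rate known for a bounded damping is $t^{-2/3}$. It is the exact rate for the indicator function of a strip (Nonnenmacher's appendix to [AL], and Stahn [S]).
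- A damping on a strip that grows like $x_+^\beta$ has exponent $(\beta+2)/(\beta+3)$ [K1, DK]. Kleinhenz and Wang [KW] extended this to $-1<\beta<0$. Their exponents approach $1/2$, but their dampings are unbounded.
- Kleinhenz [K2] asked for a bounded damping with $\mathcal R_W(\lambda)\ge c\lambda$ along a sequence. Deng [D] recently showed that there is none: $\mathcal R_W(\lambda)=o(\lambda)$ for every damping. This gives no change in the exponent.

Thus $\inf_W\alpha(W)$ was known only to lie in $[1/2,2/3]$.

### New results

**Theorem A.** *Let $0\le s<1$ and $\varepsilon>0$. There is a damping $W\in C^s(\mathbb T^2)$ such that $\mathcal R_W(\lambda)\ge\lambda^{1-s-\varepsilon}$ along a sequence $\lambda\to\infty$. In particular,*
$$\inf\{\alpha(W):W\text{ a continuous damping}\}=\tfrac12 .$$

**Theorem B.** *Give the measurable subsets of $\mathbb T^2$, modulo null sets, the complete metric $|\Omega\triangle\Omega'|$. For all $\Omega$ in a dense $G_\delta$ set, $|\Omega|>0$ and $\alpha(1_\Omega)=1/2$.*

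**Theorem C.** *For each nonempty open set $\omega\subset\mathbb T^2$ there is $\delta>0$ such that $\mathcal R_W(\lambda)=O(\lambda^{1-\delta})$ for every damping with $\operatorname{ess\,inf}_\omega W>0$. Hence $\alpha(W)\ge1/(2-\delta)>1/2$ for these dampings, and the infimum in Theorem A is not attained.*

The examples of Theorem A also work on $\mathbb T^d$, $d\ge3$, by ignoring the extra variables. I do not claim that $\delta$ is optimal, or that the exponent $1-s$ is optimal when $s>0$.

### Method

We start from the principle of Chill, Paunonen, Seifert, Stahn and Tomilov [CPSST]: the damped resolvent is governed by Hautus-type inequalities and by wavepackets of the undamped operator. Their converse Hautus argument shows that a quasimode may have a large error, provided that the error is supported in the damped region (Lemma 1).

Our quasimode is a sum of standing waves in many directions, which cancel to high order on many tiny discs. We put the damping on these discs. A source on the discs acts on each wave through its averages along the direction of that wave. The problem is therefore to find a function with prescribed line averages that is supported where the waves cancel. We solve it with quadratic splines on about $\log\lambda$ scales.

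## 2. Reduction to a single frequency

The next lemma is the argument of [CPSST, Lemma 2.11 and Thm. 3.2], with an additional source term.

**Lemma 1.** *If $u\in H^2$ and $P_\lambda u=f+W^{1/2}w$ with $f,w\in L^2$, then, with $\mathcal R=\mathcal R_W(\lambda)$,*
$$\|u\|\le\mathcal R\|f\|+\mathcal R^{1/2}\big(\lambda^{-1/2}\|w\|+\lambda^{1/2}\|W^{1/2}u\|\big).$$

*Proof.* Let $T=P_\lambda+i\lambda W$. If $T^*v=\varphi$, then $\lambda\|W^{1/2}v\|^2=|\operatorname{Im}\langle\varphi,v\rangle|\le\mathcal R\|\varphi\|^2$. By duality, $\|T^{-1}W^{1/2}\|\le(\mathcal R/\lambda)^{1/2}$. Now use $u=T^{-1}f+T^{-1}W^{1/2}(w+i\lambda W^{1/2}u)$. ∎

Sections 3–6 prove the following proposition.

**Proposition 2.** *For each integer $k\ge4$ there are nonzero vectors $n_1,\dots,n_K\in\mathbb Z^2$ with the following property. For compact $\Gamma\subset\mathbb T^2$ let*
$$\operatorname{sh}(\Gamma)=\max_j|\{n_j\cdot x:x\in\Gamma\}|,$$
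*the measure being taken in $\mathbb T$. Suppose $\operatorname{sh}(\Gamma)<1/(4K^2)$. Then for every large integer $N$ there are a number $\lambda\ge N$, a compact set $\Sigma$ disjoint from $\Gamma$, and a function $\chi:\mathbb T^2\to[0,1]$ supported in $\Sigma$, such that:*

*(a) $\operatorname{Lip}\chi\le2N^{1+1/k}$ and $|\{\chi=1\}|>0$. As $N\to\infty$, $|\Sigma|\to0$ and $\operatorname{sh}(\operatorname{supp}\chi)\to0$.*

*(b) Let $0<a\le1$ and $0\le W\le1$. If $W\ge a$ on $\{\chi=1\}$ and $W\le\chi+N^{-2}$ on $\Sigma$, then $\mathcal R_W(\lambda)\ge a\lambda^{1-3/k}$.*

**Proof of Theorem A.** Take $k\ge4$ with $3/k<\varepsilon/2$, and set $N_0=1$. For $l=1,2,\dots$ apply Proposition 2 with $\Gamma=\bigcup_{l'<l}\operatorname{supp}\chi_{l'}$, obtaining $\lambda_l,\Sigma_l,\chi_l$. Choose $N_l>N_{l-1}$ so large that, with $a_l=N_l^{-s-\varepsilon/2}$,
$$\operatorname{sh}(\operatorname{supp}\chi_l)<\frac{2^{-l}}{4K^2},\qquad a_l\le2^{-l}N_{l-1}^{-2},\qquad\|a_l\chi_l\|_{C^s}\le2^{-l}.$$
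The first condition lets the induction continue. The last can be met because $\|\chi_l\|_{C^s}\le CN_l^{s+s/k}$.

Then $W=\sum a_l\chi_l$ is a damping in $C^s$, and $W\le1$. On $\Sigma_l$ the earlier terms vanish, and the later terms add up to at most $N_l^{-2}$. So (b) gives $\mathcal R_W(\lambda_l)\ge a_l\lambda_l^{1-3/k}\ge\lambda_l^{1-s-\varepsilon}$. The last assertion follows from (1) and the known bound $\alpha(W)\ge1/2$. ∎

**Proof of Theorem B.** Let $\mathcal U_k$ consist of the sets $\Omega$ with $|\Omega|>0$ and $\mathcal R_{1_\Omega}(\lambda)>\lambda^{1-4/k}$ for some $\lambda>k$. This inequality says that some $u\in H^2$ satisfies $\|u\|>\lambda^{1-4/k}\|(P_\lambda+i\lambda1_\Omega)u\|$. Since $H^2\subset L^\infty$, the set $\mathcal U_k$ is open.

Given any $\Omega$, apply Proposition 2 with $\Gamma=\emptyset$ and $a=1$. The set $(\Omega\setminus\Sigma)\cup\{\chi=1\}$ lies in $\mathcal U_k$ and is within $|\Sigma|$ of $\Omega$. So $\mathcal U_k$ is dense.

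By Baire's theorem, $\bigcap_{k\ge4}\mathcal U_k$ is a dense $G_\delta$. On it, (1) fails for every $\alpha>1/2$. ∎

## 3. Choice of directions

Fix $k$. In Sections 3 and 4 all constants depend only on $k$. Given points $m_1,\dots,m_K\in\mathbb Z^2$, call $c\in\{0,\pm1\}^K$ a *relation* if
$$\sum_ic_iQ(m_i)=0\quad\text{for every polynomial }Q\text{ of degree at most }k+1.$$
We find relations by counting subset sums, as in the Prouhet–Tarry–Escott problem.

**Lemma 3.** *There are a circle $|m|=R$ whose lattice points $\pm m_1,\dots,\pm m_K$ are all primitive, with $K\ge4$, and a nonempty set $D\subset\{1,\dots,K\}$, such that the following holds. For each $j\in D$ there are relations $c,c'$ supported in $D$ with $c_j=c'_j=1$ and $c_ic_i'=0$ for all $i\ne j$.*

*Proof.* Let $R^2$ be the product of the first $t$ primes congruent to $1$ modulo $4$. All lattice points on the circle are primitive, $K=2^{t+1}$, and $\log R=O(t\log t)$.

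Let $v_i\in\mathbb Z^d$ list the values at $m_i$ of the monomials of degree at most $k+1$. A subfamily of the $v_i$ with distinct subset sums has at most $K_0=d\log_2(2KR^{k+1}+1)$ members. Take $t$ so large that $K>4K_0$.

Order the indices arbitrarily. Say that a set $X$ of indices *spans* $j$ if $v_j$ is a $\{0,\pm1\}$-combination of the $v_i$ with $i\in X$ and $i>j$. The elements of $X$ not spanned by $X$ have distinct subset sums, as one sees from the least index in a nontrivial relation. So there are at most $K_0$ of them.

For a uniformly random $X$, the events "$j\in X$" and "$X$ spans $j$" are independent. Hence
$$\sum_j\mathbb P(X\text{ does not span }j)\le2K_0<K/2 .$$
For some $j$ this probability is less than $1/2$, so some $X$ and its complement both span $j$. This gives a pair $c,c'$ for $j$ that is supported in $\{j,\dots,K\}$.

If no set $D$ existed, every nonempty set of indices would contain an index with no such pair supported in that set. Removing these indices one at a time would give an ordering that contradicts the previous paragraph. ∎

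Let $n_j=m_j^\perp$ be the rotation of $m_j$ by $\pi/2$. Put $I=(-\frac12,\frac12)$ and
$$\mathcal P=\{z\in\mathbb R^2:n_i\cdot z\in I\text{ for all }i\}.$$
The $2K$ lines $n_i\cdot z=\pm\frac12$ touch one circle at distinct points, so each contains a side of $\mathcal P$. By convexity, all chords $\mathcal P\cap\{n_j\cdot z=y\}$ with $y\in I$ have length at least some $c_*>0$.

Fix an odd integer $b\ge\max(3,2R/c_*)$ and put $\ell_\nu=b^{-\nu}$. A *cell of level $\nu$* is an interval $y_0+\ell_\nu I$ with $y_0\in I\cap\ell_\nu\mathbb Z$. Up to endpoints, the cells form nested partitions of $I$.

The points of $\ell_\nu\mathbb Z^2$ on the line $n_j\cdot z=y_0$ have spacing $R\ell_\nu$. Therefore
$$\#\{z_0\in\mathcal P\cap\ell_\nu\mathbb Z^2:n_j\cdot z_0=y_0\}\ge (C\ell_\nu)^{-1}. \tag{2}$$
For $\nu=0$ this holds because the set contains $z_0=0$.

## 4. A profile and its source

### The profile

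Let $B=1_I*1_I*1_I$ be the quadratic B-spline. We use three standard facts.

- The restrictions to $I$ of $B(\cdot-r)$, $r=-1,0,1$, form a basis $B_{-1},B_0,B_1$ of the polynomials of degree at most $2$.
- $\sum_rB(y-r)=1$ and $\sum_rrB(y-r)=y$.
- $b^2B(y)=\sum_rd_rB(by-r)$ with integers $0\le d_r\le b^2$. These are the coefficients of $(\sum_{|r|<b/2}z^r)^3$.

Put $C_0=KR^2$, $M=b^2+C_0+2$, and
$$\mathcal G=\Big\{\sum_{r=-1}^1\gamma_rB_r:\gamma_r\in\mathbb Z,\ |\gamma_r|\le M\Big\}.$$
Given $J\ge1$, consider the following *blocks*.

1. For each $0\le\nu\le J$ and each $3$-periodic integer sequence $(\gamma_r)$ with $|\gamma_r|\le M$, the function
$$\ell_\nu^2\sum_{|r|\le(b^\nu+1)/2}\gamma_rB(y/\ell_\nu-r).$$
2. The four functions $\pm\sum_{|r|\le C_0+2}B(y-r)$ and $\pm\sum_{|r|\le C_0+2}rB(y-r)$. They equal $\pm1$ and $\pm y$ on $[-C_0,C_0]$.

Each block is supported in $[-C_0-4,C_0+4]$. Translate the blocks so that their centres are $4C_0,8C_0,\dots,L-4C_0$, and let $F$ be their sum. Then $L\asymp J$, the function $F$ is $C^{1,1}$ and supported in $[2C_0,L-2C_0]$, and $|F|+|F'|+|F''|\le C$. Set
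$$E=\|F'\|^2/\|F\|^2\le CJ,\qquad h=F''+EF .$$
Integration by parts, and the symmetry of the list of blocks under change of sign, give
$$\int hF=\int hF'=0,\qquad\sum_{\kappa\in\mathbb Z}h(\kappa+y)=0\quad\text{a.e.} \tag{3}$$

A *site* is an integer $\kappa\in[2C_0,L-2C_0]$. It has *type* $p\in\mathcal G$ on the cell $U=y_0+\ell_\nu I$ if
$$F(\kappa+y_0+\ell_\nu t)=\ell_\nu^2\,p(t)\qquad(t\in I).$$
Let $o$ be the centre of a block that is identically zero. From now on all cells have level at most $J$. The construction gives:

- **(P1)** For each cell $U$ and each $p\in\mathcal G$, some site has type $p$ on $U$. Fix one and call it $[p]_U$, taking $[0]_U=o$.
- **(P2)** For each site there is a level such that the site has a type on every cell of that level.
- **(P3)** A site of type $B_r$ on a cell of level $\nu<J$ has a type on each subcell of level $\nu+1$.

For (P1), use the centres of the blocks of the first kind. For (P2), note that $\kappa+I$ meets at most one block. Property (P3) follows from the third fact about $B$.

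### Sources

For a $K$-tuple $\boldsymbol\kappa$ of sites and a monomial $Q$ of degree less than $k$, put
$$V_{\boldsymbol\kappa,Q}(z)=\sum_{i\in D}F(\kappa_i+n_i\cdot z)\,Q(m_i),\qquad z\in\mathbb R^2 .$$
A *source* is a family $\sigma=(\sigma_{\boldsymbol\kappa})$ of bounded real Borel functions on $\mathbb R^2$ such that $\sigma_{\boldsymbol\kappa}(z)\ne0$ implies
$$\max_i|n_i\cdot z|\le C_0,\qquad|V_{\boldsymbol\kappa,Q}(z)|\le C_1\ell_J^2,\qquad|\nabla V_{\boldsymbol\kappa,Q}(z)|\le C_1\ell_J \tag{4}$$
for all such $Q$. The constant $C_1=C_1(k)$ is fixed in Step 1 below. Sources form a vector space.

The *cost* of $\sigma$ is $\sup_z\sum_{\boldsymbol\kappa}|\sigma_{\boldsymbol\kappa}(z)|$. Its *$i$-th marginal* is the function $\sigma^{[i]}$ on $\mathbb R$ defined by
$$\int\sigma^{[i]}\varphi=\sum_{\boldsymbol\kappa}\int\sigma_{\boldsymbol\kappa}(z)\,\varphi(\kappa_i+n_i\cdot z)\,dz .$$

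**Proposition 4.** *For each $j\in D$ there is a source of cost at most $CJ^2$ whose $j$-th marginal is $h$ and whose other marginals vanish.*

*Proof.* Fix $j$, and fix $c,c'$ as in Lemma 3. Say that a source *supplies* $g$ if its $j$-th marginal is $g$ and its other marginals vanish. Let $\mathbf e_\kappa$ be formal basis vectors indexed by the sites. We identify a function $g$ on the union of the intervals $\kappa+I$ with the vector function
$$y\mapsto\sum_\kappa g(\kappa+y)\,\mathbf e_\kappa,\qquad y\in I.$$

**Step 1: elementary sources.** The *elementary vectors* of a cell $U$ are:

- (i) $\mathbf e_\kappa-\mathbf e_{[p]_U}-\mathbf e_{[p']_U}+\mathbf e_o$, where $p,p',p+p'\in\mathcal G$ and $\kappa$ has type $p+p'$ on $U$;
- (ii) $\mathbf e_\kappa-\mathbf e_o$, if $U$ has level $J$ and $\kappa$ has a type on $U$.

Let $\mathbf v$ be elementary, and let $\beta$ be a bounded Borel function vanishing off $U$. We claim that $\beta(y)\mathbf v$ is supplied by a source with
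$$\sum_{\boldsymbol\kappa}|\sigma_{\boldsymbol\kappa}(z)|\le C|\beta(n_j\cdot z)|. \tag{5}$$

Write $U=y_0+\ell I$. The polygons $z_0+\ell\mathcal P$, with $z_0$ as in (2), are disjoint. Each meets every line $n_j\cdot z=y\in U$ in a chord of length at least $c_*\ell$. By (2), the image under $z\mapsto n_j\cdot z$ of Lebesgue measure on their union has a density $\mu\ge1/C$ on $U$. Put
$$\theta_{z_0}(z)=(\beta/\mu)(n_j\cdot z)\,1_{z_0+\ell\mathcal P}(z).$$
The images of the measures $\theta_{z_0}\,dz$ add up to $\beta\,dy$.

In case (i), let $U_i$ be the cell of the same level as $U$ with centre $n_i\cdot z_0$. For $\iota,\iota'\in\{0,1\}$ form the tuple
$$\kappa_i=[\iota c_ip+\iota'c_i'p']_{U_i},$$
except that $\kappa_j=\kappa$ when $\iota=\iota'=1$. Assign the function $(-1)^{\iota+\iota'}\theta_{z_0}$ to this tuple, and sum over $z_0,\iota,\iota'$. For $\zeta\in\mathcal P$,
$$V_{\boldsymbol\kappa,Q}(z_0+\ell\zeta)=\ell^2\sum_i\big(\iota c_i\,p(n_i\cdot\zeta)+\iota'c_i'\,p'(n_i\cdot\zeta)\big)Q(m_i)=0,$$
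because $p(m^\perp\cdot\zeta)Q(m)$ and $p'(m^\perp\cdot\zeta)Q(m)$ have degree at most $k+1$ in $m$. So (4) holds.

For $i\ne j$, the site $\kappa_i$ depends on at most one of $\iota,\iota'$. Hence the four terms cancel in the $i$-th marginal. The $j$-th marginal is $\beta\mathbf v$.

In case (ii), assign $\sum\theta_{z_0}$ to the tuple with $\kappa$ in position $j$ and $o$ elsewhere, and assign $-\sum\theta_{z_0}$ to $(o,\dots,o)$. On $\kappa+U$ we have $|F|\le C\ell_J^2$ and $|F'|\le C\ell_J$. So (4) holds for a suitable $C_1$, which we now fix. The marginals are as required, and the claim follows.

**Step 2: passing between scales.** Suppose that $g$ is bounded and that, for almost every $y\in I$,
$$\sum_\kappa g(\kappa+y)=\sum_\kappa(gF)(\kappa+y)=\sum_\kappa(gF')(\kappa+y)=0. \tag{6}$$
We show that $g$ is supplied at cost at most $CJ\sup_y\sum_\kappa|g(\kappa+y)|$.

Fix $y$ satisfying (6) and lying in cells $U_0\supset\dots\supset U_J$. Say that a vector has *weight at most $w$* if it is a combination of elementary vectors of these cells, with coefficients of total absolute value at most $w$.

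Let $\Phi_\kappa$ be the polynomial that agrees with $F(\kappa+\cdot)$ on $U_J$. For any polynomial $\Phi$ of degree at most $2$, write $\Phi(y_\nu+\ell_\nu t)=\ell_\nu^2\sum_r\gamma_rB_r(t)$, where $y_\nu$ is the centre of $U_\nu$. Define
$$T_\nu\Phi=\sum_r\gamma_r\big(\mathbf e_{[B_r]_{U_\nu}}-\mathbf e_o\big),\qquad|\Phi|_\nu=\ell_\nu^{-2}|\Phi(y)|+\ell_\nu^{-1}|\Phi'(y)|+|\Phi''| .$$
Then $|\Phi|_\nu\asymp\sum|\gamma_r|$, and $|\Phi|_\nu$ is nondecreasing in $\nu$. We have three bounds.

- (α) If $\kappa$ has a type on $U_\nu$, then $\mathbf e_\kappa-\mathbf e_o-T_\nu\Phi_\kappa$ has weight at most $C$. Indeed, join $0$ to that type by at most $3M$ steps $\pm B_r$ within $\mathcal G$, and use one vector (i) for each step. One more vector (i), with $p'=0$, replaces the final site by $\kappa$.
- (β) For $\nu<J$, the vector $T_\nu\Phi-T_{\nu+1}\Phi$ has weight at most $C|\Phi|_\nu$. By (P3), we can apply (α) at level $\nu+1$ to the three sites $[B_r]_{U_\nu}$. Then use linearity.
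- (γ) The vector $T_J\Phi$ has weight at most $C|\Phi|_J$, by (ii).

For a site $\kappa$, let $\nu$ be the level given by (P2). Then $|\Phi_\kappa|_{\nu'}\le|\Phi_\kappa|_\nu\le C$ for all $\nu'\le\nu$. By (α) and (β), the vector $\mathbf e_\kappa-\mathbf e_o-T_0\Phi_\kappa$ has weight at most $CJ$.

Put $g_\kappa=g(\kappa+y)$ and $\Phi=\sum g_\kappa\Phi_\kappa$. The first condition in (6) gives
$$\sum_\kappa g_\kappa\mathbf e_\kappa=\sum_\kappa g_\kappa(\mathbf e_\kappa-\mathbf e_o-T_0\Phi_\kappa)+T_0\Phi .$$
The other two conditions say that $\Phi$ has a double zero at $y$. Therefore $|\Phi|_\nu=|\Phi''|\le C\sum|g_\kappa|$ at *every* level $\nu$. By (β) and (γ), $T_0\Phi$ has weight at most $CJ\sum|g_\kappa|$. The same bound follows for $\sum g_\kappa\mathbf e_\kappa$.

On each cell of level $J$, the coefficients in this decomposition are fixed linear functions of $(g_\kappa)$, so they are measurable in $y$. Step 1 and (5) now give the required source.

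**Step 3: reduction to (6).** We use functions that are invisible from all directions but one, known in tomography as ghosts. Let $t_i$, $i\ne j$, be independent and uniform on $I$, and put
$$\mathbf z=\sum_{i\ne j}\frac{t_i\,m_i}{n_j\cdot m_i}.$$
This random vector has a bounded density $\Theta$, supported where all $|n_i\cdot z|\le C_0/2$. The variable $n_j\cdot\mathbf z=\sum t_i$ has an even density $\phi$, whose Fourier transform vanishes to order $K-1\ge2$ at the nonzero integers. By Poisson summation,
$$\sum_{r\in\mathbb Z}\phi(r+y)=1,\qquad\sum_{r\in\mathbb Z}(r+y)\phi(r+y)=0. \tag{7}$$

Let $f$ be bounded and $1$-periodic with mean zero. For $i\ne j$, the variable $n_i\cdot\mathbf z$ does not depend on $t_i$. Averaging over $t_i$ gives
$$\mathbb E\big[f(n_j\cdot\mathbf z)\,\varphi(n_i\cdot\mathbf z)\big]=0\quad\text{for all bounded }\varphi. \tag{8}$$

For $d=0,1$, let $\kappa_d^\pm$ be the centre of the block of the second kind that equals $\pm y^d$. For each sign, take a tuple with $\kappa_j=\kappa_d^\pm$ and $F(\kappa_i+y)=\pm c_iy^d$ for all $i$ and $|y|\le C_0$. Its entries can be chosen among $\kappa_d^+,\kappa_d^-,o$. Assign $f(n_j\cdot z)\Theta(z)$ to this tuple. Since $c$ is a relation, every $V_{\boldsymbol\kappa,Q}$ vanishes near $\operatorname{supp}\Theta$, so this is a source. By (8), it supplies $f\,\phi(\cdot-\kappa_d^\pm)$, at cost at most $C\|f\|_\infty$.

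Let $f_0$ and $f_1$ be the $1$-periodizations of $hF$ and $hF'$. They are bounded by $CJ$, and have mean zero by (3). Thus
$$g_d=\tfrac12f_d\,\big(\phi(\cdot-\kappa_d^+)-\phi(\cdot-\kappa_d^-)\big),\qquad d=0,1,$$
are supplied at cost at most $CJ$.

By (7), the three sums in (6) equal $(0,f_0,0)$ for $g_0$ and $(0,0,f_1)$ for $g_1$. By (3), they equal $(0,f_0,f_1)$ for $h$. So $h-g_0-g_1$ satisfies (6), and Step 2 supplies it at cost at most $CJ^2$. ∎

## 5. Transfer to the torus

Let $\Gamma$ be as in Proposition 2. Constants may now also depend on $\Gamma$. Write $\mathbb Z_q=\mathbb Z/q\mathbb Z$.

By compactness of $\Gamma$, we can fix a prime $q_0>R^2$ such that each set
$$Z_j=\{t\in\mathbb Z_{q_0}:[t/q_0,(t+1)/q_0]\text{ meets }n_j\cdot\Gamma\}$$
has at most $q_0/(4K^2)$ elements. Choose distinct primes $q_1,\dots,q_K\in(L^2,2^KL^2]$. None of $q_0,\dots,q_K$ divides any $\det(n_i,n_j)$ with $i\ne j$.

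Put $q'=q_1\cdots q_K$ and $q=q_0q'\le CJ^{2K}$, and define
$$X_j=\{0\le\xi<q:\ q_j\mid\xi,\ \lfloor\xi/q'\rfloor\notin Z_j\},\qquad G_j=\bigcup_{\xi\in X_j}\Big[\frac\xi q,\frac{\xi+L}q\Big]\subset\mathbb T .$$
Since $L^2<q_j$ and $q_j\mid q'$, the arcs in $G_j$ are disjoint, $|G_j|\le1/L$, and $G_j$ does not meet $n_j\cdot\Gamma$.

**Lemma 5.** *For each $\boldsymbol\kappa\in\mathbb Z^K$ there is a signed measure $w_{\boldsymbol\kappa}$ on $\mathbb Z_q^2$, of total variation at most $8K$, with two properties. It is supported where $n_i\cdot\mathbf a-\kappa_i\in X_i$ for all $i$. Its image under each map $\mathbf a\mapsto n_i\cdot\mathbf a-\kappa_i$ is the uniform probability measure on $X_i$.*

*Proof.* First let $\mathbf t$ be uniform on $\mathbb Z_{q_0}^2$, and let $\xi_i=n_i\cdot\mathbf t+d_i$ with arbitrary constants $d_i$. The $\xi_i$ are uniform and pairwise independent.

Consider the space of tuples $f=(f_i)$ of real functions on $\mathbb Z_{q_0}$ that have a common mean $\bar f$ and satisfy $f_i=0$ on $Z_i$. Give it the supremum norm, and put
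$$\mathsf Sf=\Big(\sum_if_i(\xi_i)-(K-1)\bar f\Big)\prod_i1_{\xi_i\notin Z_i},\qquad(\mathsf Mf)_i(\xi)=\mathbb E[\mathsf Sf\mid\xi_i=\xi].$$
The operator $\mathsf M$ maps this space to itself. Without the product of indicators it would be the identity. Given $\xi_i=\xi\notin Z_i$, the product vanishes with probability at most $1/(4K)$. Since the first factor is at most $2K\|f\|_\infty$ in absolute value, $\|\mathsf M-\mathrm{Id}\|\le1/2$.

Apply $\mathsf S\mathsf M^{-1}$ to the indicator functions of the complements of the $Z_i$, normalized to have mean one. We obtain the density of a signed measure on $\mathbb Z_{q_0}^2$ of total variation at most $8K$. It is supported where all $\xi_i\notin Z_i$, and its image under each $\xi_i$ is the uniform probability measure off $Z_i$.

Now choose $\mathbf a_0\in\{0,\dots,q'-1\}^2$ uniformly subject to $n_i\cdot\mathbf a_0\equiv\kappa_i\pmod{q_i}$ for all $i$. Write
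$$n_i\cdot\mathbf a_0-\kappa_i=r_i+q'd_i,\qquad0\le r_i<q'.$$
Modulo $q_l$, the point $\mathbf a_0$ is uniform on a line, and for $i\ne l$ the form $n_i$ maps this line bijectively onto $\mathbb Z_{q_l}$. By the Chinese remainder theorem, $r_i$ is uniform on the multiples of $q_i$ in $[0,q')$.

For $\mathbf a=\mathbf a_0+q'\mathbf t$ we have $n_i\cdot\mathbf a-\kappa_i\equiv r_i+q'\xi_i\pmod q$. For each $\mathbf a_0$, give $\mathbf t$ the signed measure constructed above. Averaging over $\mathbf a_0$ gives $w_{\boldsymbol\kappa}$. ∎

Let $\sigma^j$ be the source from Proposition 4. Define functions on $\mathbb T^2$ by
$$A_j(x)=\sum_{\xi\in X_j+q\mathbb Z}F(q\,n_j\cdot x-\xi)\quad(j\in D),\qquad A_j=0\quad(j\notin D),$$
$$\Xi(x)=-R^2q^3\sum_{j\in D}|X_j|\sum_{\boldsymbol\kappa}\sum_{\mathbf a\in\mathbb Z^2}w_{\boldsymbol\kappa}(\mathbf a\bmod q)\,\sigma^j_{\boldsymbol\kappa}(qx-\mathbf a).$$
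Then $\|\Xi\|_\infty\le CJ^C$.

Let $\Pi_i$ be the orthogonal projection onto functions of $n_i\cdot x$, that is, onto the frequencies orthogonal to $m_i$. For a source $\sigma$ and a continuous function $\varphi$ on $\mathbb T$, Lemma 5 gives
$$\int_{\mathbb T^2}\sum_{\boldsymbol\kappa,\mathbf a}w_{\boldsymbol\kappa}(\mathbf a)\sigma_{\boldsymbol\kappa}(qx-\mathbf a)\,\varphi(n_i\cdot x)\,dx=\frac1{q|X_i|}\int_{\mathbb T}\sum_{\xi\in X_i+q\mathbb Z}\sigma^{[i]}(qy-\xi)\,\varphi(y)\,dy .$$
Hence, by Proposition 4,
$$\Pi_i\Xi=(-\Delta-R^2q^2E)A_i,\qquad1\le i\le K. \tag{9}$$

Let $S$ be the closure of $\{\Xi\ne0\}$. It is nonempty, since $h\ne0$. If $\Xi(x)\ne0$, then $x=(\mathbf a+z)/q$ with $w_{\boldsymbol\kappa}(\mathbf a)\sigma^j_{\boldsymbol\kappa}(z)\ne0$ for some $j,\boldsymbol\kappa$. Let $x'=(\mathbf a+z')/q$ with $|z'-z|\le1/R$. Then $\kappa_i+n_i\cdot z'\in[0,L]$ for all $i$. So $n_i\cdot x'\in G_i$ for all $i$, and $\sum_iA_i(x')Q(m_i)=V_{\boldsymbol\kappa,Q}(z')$.

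The second derivatives of $V_{\boldsymbol\kappa,Q}$ are bounded. Thus (4) shows that, whenever $\operatorname{dist}(x,S)<1/(qR)$,
$$n_i\cdot x\in G_i\ \text{ for all }i,\qquad\Big|\sum_iA_i(x)Q(m_i)\Big|\le C\big(\ell_J+q\operatorname{dist}(x,S)\big)^2, \tag{10}$$
for all monomials $Q$ of degree less than $k$.

## 6. Proof of Proposition 2

Let $N$ be large. Put $\rho=N^{-1/2+1/(2k)}$, and let $J$ be the least integer with $\ell_J\le\rho$. Then $J\asymp\log N$. Write $X\lessapprox Y$ for $X\le C(\log N)^CY$. In particular $q,E,\|\Xi\|_\infty\lessapprox1$.

With $\vartheta(t)=\min\{1,(2-t)_+\}$, define
$$\lambda^2=4\pi^2N^2R^2+R^2q^2E,\qquad\Sigma=\bigcup_j\{x:n_j\cdot x\in G_j\},$$
$$\chi(x)=\vartheta\big(\rho^{-1}\operatorname{dist}(x,S)\big)\,\vartheta\big(N^{1/k}\operatorname{dist}(Nx,\mathbb Z^2)\big).$$
Then $N\le\lambda\le CN$, $\Sigma\cap\Gamma=\emptyset$, and $|\Sigma|\le K/L$. By (10), $\operatorname{supp}\chi\subset\Sigma$ and $\operatorname{sh}(\operatorname{supp}\chi)\le1/L$. The Lipschitz bound is immediate, and $|\{\chi=1\}|>0$ because $N\rho\to\infty$. This proves (a).

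**The main term.** Let a tilde denote convolution with a fixed smooth probability density on the unit disc, rescaled to radius $\rho$. Since $\rho\sqrt N=N^{1/(2k)}$, the parts of $\tilde A_j$ and $\tilde\Xi$ at frequencies $|\eta|>\sqrt N$ are $O(N^{-\infty})$ in $L^2$. Put
$$u_0=2\sum_j\tilde A_j(x)\cos(2\pi Nm_j\cdot x).$$
This function is bounded by $C$ and supported in $\Sigma$. The terms $\tilde A_je^{\pm2\pi iNm_j\cdot x}$ are orthogonal up to $O(N^{-\infty})$. For $j\in D$ we have $\tilde A_j=1$ on a set of measure at least $1/q$. Therefore $1\lessapprox\|u_0\|$.

Since $m_j\cdot\nabla\tilde A_j=0$, equation (9) gives
$$P_\lambda u_0=2\sum_j\cos(2\pi Nm_j\cdot x)\,\Pi_j\tilde\Xi . \tag{11}$$

If $x\in\operatorname{supp}\chi$, then $Nx\equiv Y\pmod{\mathbb Z^2}$ with $|Y|\le2N^{-1/k}$. By Taylor's formula, for $|m|=R$ the function $\cos(2\pi m\cdot Y)$ equals a polynomial in $m$ of degree less than $k$, with bounded coefficients, plus $O(1/N)$. Apply (10) at the points within $\rho$ of $x$. This gives
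$$|u_0|\le C(q^2\rho^2+N^{-1})\lessapprox N^{-1+1/k}\quad\text{on }\operatorname{supp}\chi. \tag{12}$$

**Moving the error into the damped region.** Let $\psi$ be the multiple of the indicator function of $\{\operatorname{dist}(Y,\mathbb Z^2)\le N^{-1/k}\}$ for which $\hat\psi(m)=1$ whenever $|m|=R$. It exists by radial symmetry, and $\|\psi\|\le CN^{1/k}$. Put
$$g(x)=\tilde\Xi(x)\,\psi(Nx).$$
Then $g$ vanishes off $\{\chi=1\}$, and $\|g\|\lessapprox N^{1/k}$.

Up to $O(N^{-\infty})$ in $L^2$, the function $g$ is the sum of the terms
$$\hat\psi(m)\,\hat{\tilde\Xi}(\eta)\,e^{2\pi i(Nm+\eta)\cdot x},\qquad m\in\mathbb Z^2,\ |\eta|\le\sqrt N,$$
which have distinct frequencies. By (11), the terms with $|m|=R$ and $m\cdot\eta=0$ add up to $P_\lambda u_0+O(N^{-\infty})$.

On every other term, the symbol $4\pi^2|Nm+\eta|^2-\lambda^2$ of $P_\lambda$ has absolute value at least $N$:

- if $|m|\ne R$, then $\big||Nm+\eta|-NR\big|\ge N/C$;
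- if $|m|=R$ and $m\cdot\eta\ne0$, then $\big|2Nm\cdot\eta+|\eta|^2\big|\ge N$.

Dividing these terms by the symbol gives $u_1\in H^2$ with $\|u_1\|\lessapprox N^{-1+1/k}$. The function $u=u_0+u_1$ satisfies
$$P_\lambda u=g+f,\qquad\|f\|\le N^{-2},\qquad1\lessapprox\|u\| .$$

**Conclusion.** Let $W$ be as in (b). By (12),
$$\|W^{1/2}u\|\le\|\chi^{1/2}u_0\|+N^{-1}\|u_0\|+\|u_1\|\lessapprox N^{-1+1/k}.$$
Also $g=W^{1/2}w$ with $\|w\|\lessapprox a^{-1/2}N^{1/k}$. Lemma 1 gives
$$1\lessapprox N^{-2}\mathcal R_W(\lambda)+\big(\mathcal R_W(\lambda)/a\big)^{1/2}N^{-1/2+1/k}.$$
Hence $aN^{1-2/k}\lessapprox\mathcal R_W(\lambda)$, with constants independent of $a$ and $W$. For large $N$ this proves (b). ∎

## 7. Proof of Theorem C

The notation of this section is independent of Sections 3–6. We project onto a wavepacket, as in [CPSST, §3], and use the classical clustering of lattice points near a circle, which goes back to Jarník (compare [J]). We then show that each resulting wave is separately small on the damping, and finish with an ordinary differential equation. Deng [D] uses a qualitative reduction to one dimension.

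We need the Turán–Nazarov inequality [N], which is also applied to rough damping in [JS]. If $p$ is a linear combination of at most $K$ exponentials $e^{i\theta y}$ with $\theta$ real, and $Y$ is a subset of positive measure of an interval $U$, then
$$\sup_U|p|\le(C|U|/|Y|)^{K-1}\sup_Y|p|. \tag{13}$$

Fix $0\le\phi\in C_c^\infty(\omega)$ with $\int\phi=1$, and fix $R\ge1$ with $\sum_{|\eta|>R}|\hat\phi(\eta)|\le\frac12$. Let $\mathcal M$ be the set of primitive lattice vectors of length at most $R$, and let $K=\#\mathcal M$. Put
$$\delta=\frac1{1000K},\qquad H=\lambda^{1/10},\qquad\Lambda=\lambda^{\delta/2}=H^{1/(200K)} .$$
Implicit constants may depend on $W$ and $\omega$.

Suppose that $\mathcal R_W(\lambda)>\lambda^{1-\delta}$ for arbitrarily large $\lambda$. For such $\lambda$ there is $u$ with $\|u\|=1$ for which $f=(P_\lambda+i\lambda W)u$ satisfies $\|f\|\le\Lambda^2/\lambda$. Taking the imaginary part of $\langle f,u\rangle$ gives
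$$\|W^{1/2}u\|\le\Lambda/\lambda,\qquad P_\lambda u=f+W^{1/2}w\quad\text{with }\|w\|\le\Lambda. \tag{14}$$
We show that $\|u\|\to0$, which is a contradiction.

**Step 1: finitely many waves.** Let $\mu=\lambda/2\pi$, and let $v$ be the projection of $u$ onto the frequencies in
$$\mathcal F=\{\xi\in\mathbb Z^2:\ \big||\xi|^2-\mu^2\big|\le H\}.$$
By (14), $\|u-v\|\lesssim\Lambda/H$. Since $\phi\lesssim W$, also $\int\phi|v|^2\lesssim\Lambda^2/H^2$.

Join $\xi$ and $\xi+\eta$ in $\mathcal F$ when $0<|\eta|\le H$. Then $|\xi\cdot\eta|\le2H|\eta|$. Two linearly independent edges at $\xi$ would give $|\xi|\lesssim H^3$ by Cramer's rule, which is impossible. So each connected component $\mathcal C$ lies on a line.

Let $v_{\mathcal C}$ be the corresponding part of $v$. Pairs of distinct components contribute at most $\sum_{|\eta|>H}|\hat\phi(\eta)|\lesssim H^{-2}$ to $\int\phi|v|^2$. Hence
$$\sum_{\mathcal C}\int\phi|v_{\mathcal C}|^2\lesssim\Lambda^2/H^2 .$$
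If $\mathcal C$ is a point, or its primitive direction is longer than $R$, then $\int\phi|v_{\mathcal C}|^2\ge\frac12\|v_{\mathcal C}\|^2$. The sum of these components therefore has norm $O(\Lambda/H)$.

Each $\xi$ in a remaining component satisfies $|\xi\cdot m^\perp|\lesssim H$ and $\xi\cdot m>0$ for some $m\in\mathcal M$. Thus $(\xi\cdot m)^2=|m|^2\mu^2+O(H^2)$, and $\xi\cdot m$ is the integer $l_m$ nearest to $|m|\mu$.

For each $m$ that occurs, let $u_m$ and $v_m$ be the projections of $u$ and $v$ onto the frequencies with $\xi\cdot m=l_m$. Then $v_m$ has $O(H)$ frequencies, all within $O(H)$ of $\mu m/|m|$. In particular these sets of frequencies are disjoint, and
$$\Big\|u-\sum_mv_m\Big\|+\sum_m\|u_m-v_m\|\lesssim\Lambda/H. \tag{15}$$

**Step 2: each wave is small on the damping.** Tile $[0,1]^2$ by squares of side $1/\lceil\lambda\rceil$. By the frequency localization, on each square $\mathcal S$ there are constants $c_m$ with
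$$v_m=c_me^{i\lambda m\cdot x/|m|}+O(H^2/\lambda).$$
Let $\Psi=\sum c_me^{i\lambda m\cdot x/|m|}$ and $|c|^2=\sum|c_m|^2$.

Fix a direction onto which the vectors $m/|m|$, $m\in\mathcal M$, have distinct projections. By linear independence of exponentials, $\sup|\Psi|\gtrsim|c|$ on every segment of length $2/\lambda$ in this direction. If $c\neq0$, then (13) and Fubini's theorem give
$$|\{x\in\mathcal S:|\Psi(x)|\le t|c|\}|\lesssim t^{1/K}|\mathcal S|,\qquad0<t<1 .$$
Consequently
$$\int_{\mathcal S}W|c|^2\lesssim t^{1/K}\int_{\mathcal S}|c|^2+t^{-2}\int_{\mathcal S}W|\Psi|^2 .$$
Sum over the squares with $t=H^{-1/2}$, and use (14) and (15). We get
$$\int W|u_m|^2\lesssim H^{-1/(2K)}+\Lambda^2/H\lesssim\Lambda^{-100}. \tag{16}$$

**Step 3: each wave is small.** Fix $m$. Use orthonormal coordinates $y$ along $m^\perp$ and $y'$ along $m$. Then $u_m=A(y)e^{2\pi il_my'/|m|}$, where $A$ has period $1/|m|$ up to a constant unimodular factor. Integrals and norms below are over one period.

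Let $\overline W(y)$ be the average of $W$ in $y'$. It is bounded, and bounded below by a positive constant on a fixed interval $U$. Project (14) onto the frequencies of $u_m$ and apply the Cauchy–Schwarz inequality in $y'$. For a real number $E$ we get
$$-A''-EA=G,\qquad|G|\le G_0+\overline W^{1/2}G_1,\qquad\|G_0\|\lesssim\Lambda^2/\lambda,\quad\|G_1\|\lesssim\Lambda .$$
Also $\|A\|\lesssim1$, and $\int\overline W|A|^2\lesssim\Lambda^{-100}$ by (16).

*Case $E\le-\Lambda^4$.* Pairing the equation with $A$ gives $\|A\|\lesssim\Lambda^{-3}$.

*Case $E\ge\Lambda^4$.* Variation of constants gives $A=c_+e^{i\sqrt Ey}+c_-e^{-i\sqrt Ey}+O(1/\Lambda)$. Since $\|A\|_{L^2(U)}\lesssim\Lambda^{-50}$, we get $|c_\pm|\lesssim1/\Lambda$, and so $\|A\|\lesssim1/\Lambda$.

*Case $|E|<\Lambda^4$.* Here $\|A\|_{H^2}+\|A'\|_\infty\lesssim\Lambda^4$. For a real function $\varphi\in H^2$, let $\varphi_\tau$ be its truncation to $[-\tau,\tau]$. Integration by parts gives
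$$\int_{|\varphi|<\tau}|\varphi'|^2=\int\varphi_\tau'\varphi'\le\tau\big(2\|\varphi'\|_\infty+\|\varphi''\|_{L^1}\big).$$
Apply this to the real and imaginary parts of $A$, with $\tau=\Lambda^{-32}$. Then
$$\int\overline W|A'|^2\lesssim\tau\Lambda^4+\tau^{-2}\Lambda^8\int\overline W|A|^2\lesssim\Lambda^{-28}.$$
It follows that $\int|G|(|A|+|A'|)\lesssim\Lambda^{-13}$, and that $|A(y_0)|+|A'(y_0)|\lesssim\Lambda^{-14}$ for some $y_0\in U$.

The derivative of $|A'|^2+E|A|^2$ is $-2\operatorname{Re}(G\overline{A'})$. Hence this quantity is $O(\Lambda^{-13})$ everywhere. Moreover,
$$\int\big(|A'|^2-E|A|^2\big)=\int G\overline A=O(\Lambda^{-13}).$$
Adding the two estimates gives $\|A'\|^2\lesssim\Lambda^{-13}$. Together with the bound on $A(y_0)$, this gives $\|A\|\lesssim1/\Lambda$.

In every case $\|u_m\|\lesssim1/\Lambda$. By (15), $\|u\|\to0$, which contradicts $\|u\|=1$. Hence $\mathcal R_W(\lambda)\le\lambda^{1-\delta}$ for all large $\lambda$, and (1) completes the proof. ∎
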